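\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\RG}{R\Gamma}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\dR}{\mathrm{dR}}
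\newcommand{\cris}{\mathrm{cris}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Pf}{\mathrm{Pf}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{The parity conjecture at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parity conjecture predicts that the root number of a geometric symplectic $p$-adic Galois representation determines the parity of the dimension of its Bloch--Kato Selmer group. We study the case $p=2$, in any dimension and over any number field. We prove that the truth of the conjecture depends only on the semisimplified residual representation. In particular, it holds after every quadratic base change and whenever the residual image is a $2$-group. We then deduce the conjecture for all $2$-adic representations from the finiteness of Tate--Shafarevich groups of Jacobians, a proof of which has recently been announced. The main step expresses the failure of the conjecture as the determinant of a unit in a group ring and analyzes this unit with the integral logarithm.
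\end{abstract}

\maketitle

\section{Introduction}

\subsection{The parity conjecture}
Let $K$ be a number field and let $V$ be a $p$-adic representation of $G_K$. Suppose that $V$ is \emph{geometric} (finitely ramified, and de Rham above $p$) and \emph{symplectic} (identified with $V^\vee:=V^*(1)$ by an alternating form). The conjectures of Bloch and Kato \cite{BK90} predict that
\begin{equation}\label{par}\tag{$\bigstar$}
(-1)^{\dim H^1_f(K,V)-\dim H^0(K,V)}\overset{?}{=}w(V).
\end{equation}
For $K=\bQ$, the root number is $w(V)=w_\infty(V)\prod_\ell w_\ell(V)$, where $w_\ell(V)=\pm1$ is the $\eps$-factor of the Weil--Deligne representation at $\ell$, and $w_\infty(V)$ is $-1$ raised to the sum of the positive Hodge--Tate weights. In general, $w(V)=w(\Ind_K^\bQ V)$. We write $\delta(V)$ for the product of the two sides of \eqref{par}. It is multiplicative in direct sums and invariant under induction.

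For the Tate module of an abelian variety, \eqref{par} is the $p$-parity conjecture. The case $p=2$ gave rise to the local formula of Kramer and Tunnell \cite{KT82}, whose proof was completed by T.~and V.~Dokchitser \cite{DD11} and by \v{C}esnavi\v{c}ius and Imai \cite{CI16}. Its global content is \eqref{par} for the base change of an elliptic curve to a quadratic extension.

\subsection{Known cases}
Besides that case, the $2$-parity conjecture is known for elliptic curves over totally real fields \cite{DD11,Nek13,GM22}. Under conditions on the reduction, it is known for hyperelliptic Jacobians over quadratic extensions \cite{Mor23} and for abelian surfaces whose $2$-torsion field is a $2$-extension \cite{DM23,Geh26}. Green and Maistret \cite{GM22} showed that for elliptic curves it depends only on the $2$-torsion. Gehrunger \cite[\S1]{Geh26} also points to recently announced work on the rank formula and the functional equation, which would settle the case of abelian varieties.

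For general $V$, one knows that $\delta$ is constant in families satisfying a Panchishkin condition \cite{Nek07,PX14}. Its invariance under congruences was studied for odd $p$ by Mazur and Rubin \cite{MR07} and Nekov\'a\v{r} \cite{Nek15}. Burungale, Kobayashi, Nakamura and Ota \cite{BKNO25} proved this invariance in dimension $2$ when $p$ is odd and totally split in $K$. The results below impose no condition on the field, the dimension, the weights, the ramification or the residual image.

\begin{thm}[Theorem \ref{cong}]\label{A}
Let $p$ be any prime and let $V$ be geometric and symplectic. If every self-dual irreducible constituent of its reduction $\ov V$ has even multiplicity, then \eqref{par} holds. Consequently, $\delta(V)$ depends only on the semisimplification of $\ov V$.
\end{thm}

Our subject is $p=2$. The odd primes are included because \S\ref{jac} needs them.

\begin{cor}\label{B}
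Let $p=2$. Then \eqref{par} holds for $V$ over every quadratic extension of $K$, and it holds over $K$ if the residual image of $V$ is a $2$-group. In particular, the $2$-parity conjecture holds for every abelian variety $A/K$ for which $K(A[2])/K$ is a $2$-extension.
\end{cor}

Indeed, a quadratic base change induces to $V\oplus(V\otimes\eta)$ with $\eta\equiv1\bmod 2$, and a $2$-group has no nontrivial irreducible representation in characteristic $2$.

\begin{thm}[Theorem \ref{main}]\label{C}
Suppose that the Tate--Shafarevich groups of Jacobians over number fields are finite. Then \eqref{par} holds for every geometric symplectic $2$-adic representation of every number field.
\end{thm}

\subsection{The method of proof: units in group rings}
We express $\delta$ through a function $u$ that is defined on all representations and is a limit of determinants of units in group rings. After a normalization, $u(\rho)u(\rho^\vee)=1$. For odd $p$ this gives Theorem \ref{A} at once, because $1\not\equiv-1\bmod p$. For $p=2$ it directly controls only congruences modulo $4$, which excludes even quadratic twists. We pass from $4$ to the maximal ideal by means of the integral logarithm of Oliver and Taylor (Lemma \ref{K1}) and Hilbert's Theorem 90 (Proposition \ref{even}).

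The local ingredient of $u$ is a form of the $\eps$-isomorphisms conjectured by Kato and by Fukaya--Kato \cite{FK06}; their use for parity questions goes back to \cite{BKNO25}. At $p$ we construct what we need from the bases of $D^{\psi=0}$ that appear in \cite{Col10,KPX14}. Nakamura \cite{Nak17b} constructed such isomorphisms in rank $2$ and proposed an extension to higher rank, and the idea of comparing lattices in $D[1/t]$ comes from \cite{IN23}. As in \cite{DD11}, one local sign is determined globally, using Hilbert modular forms, and induction theorems reduce questions to small Galois groups.

\subsection{Reliance on finiteness}
Theorem \ref{A} and Corollary \ref{B} are unconditional, but we do not prove Theorem \ref{C} without its hypothesis. According to \cite[\S1]{Geh26}, the finiteness of Tate--Shafarevich groups has been established in a recent preprint of OpenAI. We have not checked that preprint, so we keep the hypothesis visible. It is used once, in the proof of Proposition \ref{dih}, for Jacobians of explicit covers of $\bP^1$.

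\subsection{Notation and conventions}
\begin{itemize}
\item $E\subset\bC_p$ is a finite extension of $\bQ_p$, enlarged freely, with integers $\cO$. We put $W=W(\ov\bF_p)\subset\bC_p$, and extend lines to $\bC_p$ without comment.
\item $R(K)$ is the Grothendieck group of $\ov\bF_p$-representations of $G_K$, and $\ov V\in R(K)$ is the class of the reduction of $V$. A class in a Grothendieck group with duality is \emph{even} if it has the form $y+y^\vee$. The hypothesis of Theorem \ref{A} says that $\ov V$ is even.
\item A symplectic object of the form $\rho\oplus\rho^\vee$ is \emph{hyperbolic}.
\item The cyclotomic character $\chi_p$ has Hodge--Tate weight $1$. We fix a basis of $\bZ_p(1)$, so the determinant of a symplectic object has a Pfaffian basis $\Pf$.
\item For symplectic objects of dimension $2g$, the relation $a\doteq b$ means that $a/b$ is a nonzero constant that depends only on $g$ and on the auxiliary choices in force.
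\item Determinants of complexes are those of Knudsen--Mumford, $\chi$ is the Euler characteristic, and $h^i=\dim H^i$. Uniformizers correspond to geometric Frobenii $\phi$. We form $\eps$-factors with additive characters of conductor $\bZ_\ell$ and self-dual measures.
\end{itemize}

\section{Orientations and determinants}\label{alg}

This section contains the algebra that we need. Lemma \ref{ratio} converts parities into ratios of bases, and Lemma \ref{K1} is our tool for $p=2$.

\subsection{Lagrangians}
Let $C$ be a perfect complex over $E$ with a perfect pairing $C\otimes C\to E[-2]$ that is skew in the graded sense, so symmetric on $H^1$. A \emph{Lagrangian} is a map $L\to C$, with a skew null-homotopy of the induced pairing on $L$, for which $L\to C\to L^*[-2]$ is an exact triangle. It gives a basis $o_L$ of $\det C=\det L\otimes(\det L)^{-1}$.

Local Tate duality for a symplectic representation gives such a $C$, and Poitou--Tate duality gives such an $L$. Here one replaces cup products by their skew-symmetrizations, which are functorially homotopic to them in characteristic $0$.

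\begin{lem}\label{ratio}
Let $L_1,L_2$ be Lagrangians such that $M=\fib(L_1\oplus L_2\to C)$ has cohomology in degrees $[0,3]$. Then
\[
o_{L_1}/o_{L_2}=(-1)^{h^0(M)+h^1(M)+\chi(L_1)}.
\]
In particular, let $C=C'\oplus C''$ with isotropic summands, and let $L=L'\oplus L''$ be a Lagrangian compatible with this splitting. If $C$ and $L$ have cohomology in degrees $[0,2]$, then
\begin{equation}\label{split}
o_L=(-1)^{\chi(L'')}o_{C'}.
\end{equation}
\end{lem}

\begin{proof}
The null-homotopies give a skew duality $j\colon M\simeq M^*[-3]$. It identifies the triangle $\fib(L_1\to C)\to M\to L_2$ with the dual of the triangle $\fib(L_2\to C)\to M\to L_1$. Since $\det(M^*[-3])=\det M$, the determinant of $j$ is a scalar. By the identification of triangles, it is $(o_{L_1}/o_{L_2})^{\pm1}$ up to a sign that depends only on $\chi(L_1)$. On cohomology, $j$ is a sum of pairs of dual lines, so $\det j=\sigma_0^{h^0(M)}\sigma_1^{h^1(M)}$ for universal signs $\sigma_0,\sigma_1$.

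These signs can be read off from examples. In a hyperbolic plane in degree $1$, equal isotropic lines give the ratio $1$ and distinct ones give $-1$, so $\sigma_1=-1$. Comparing $L_1=L_2=E\oplus E[-1]$ in $L_1\oplus L_1^*[-2]$ with the zero complex gives $\sigma_0\sigma_1=1$. The case $L_1=L_2$ fixes the remaining sign. For \eqref{split}, note that $M=L'\oplus L'^*[-3]$.
\end{proof}

\subsection{Determinantal functions}\label{detfn}
Let $\cG$ be a compact $p$-adic Lie group and put $\Omega=\bZ_p[[\cG]]$. An element $x$ of $K_1$ of a group algebra has a determinant $\Det_U(x)$ on every representation $U$ that is free over a commutative coefficient ring.

Call a $\bC_p^\times$-valued function $f$ on representations of $\cG$ \emph{determinantal} if, for all $V_1,\dots,V_k$ and all $N$, there is an $x\in K_1(W[[\cG]])$ with
\[
f(V_i)\equiv\Det_{V_i}(x)\bmod p^N\qquad(1\le i\le k).
\]
Since units lift, it suffices to find $x$ in $K_1((W/p^N)[G])$ for a finite quotient $G$ through which lattices in the $V_i$ factor modulo $p^N$. Determinantal functions form a group. They are multiplicative in exact sequences, and modulo the maximal ideal they depend only on the reduction of the representation.

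Let $P$ be a perfect complex of right $\Omega$-modules whose class in $K_0(\Omega)$ vanishes. A trivialization of its determinant \cite[\S1.2]{FK06} gives a basis of $\det(P\otimes^L_\Omega V)$ for every $V$. A system of bases is \emph{integral} if it differs from such a system by a determinantal function.

We apply this to Galois cohomology with coefficients in $\Omega$, which commutes with $-\otimes^L_\Omega V$ \cite[\S1.6]{FK06}. Classes in $K_0(\Omega)$ are then given by the Euler characteristic formulas. We always assume that $\chi_p$ factors through $\cG$. Then $V\mapsto V^\vee$ comes from an anti-automorphism of $\Omega$ and preserves these notions.

\subsection{The integral logarithm}\label{oliver}
Let $G$ be finite, with set of conjugacy classes $\mathcal C$. The homomorphism $\log\colon K_1(W[G])\to W[1/p][\mathcal C]$ is characterized by $\operatorname{tr}_\rho(\log x)=\log\Det_\rho(x)$. Put $\Phi(a[g])=\sigma(a)[g^p]$, where $\sigma$ is the Frobenius of $W$. The operator $1-\Phi/p$ is injective, and we set $\Log=(1-\Phi/p)\log$. We use three facts from \cite[Ch.~6--7]{Oli88} and \cite{IV12}.
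\begin{enumerate}
\item[(a)] $SK_1(W[G])=1$. That is, $x$ is determined by the $\Det_\rho(x)$ in characteristic $0$.
\item[(b)] The image of $\Log$ is $W[\mathcal C]$. (Surjectivity reduces to cyclic groups, hence to cyclic $p$-groups. There the cokernel over a finite unramified ring dies in an unramified extension.)
\item[(c)] If $G$ is a $p$-group and all the $\Det_\rho(x)$ are roots of unity, then $x=\zeta h$ with $\zeta\in W^\times$ a root of unity and $h\in G^\ab$ (Wall).
\end{enumerate}

\begin{lem}\label{K1}
Let $p=2$ and let $\omega\colon G\to\{\pm1\}$ be a character. Put $g^\dagger=\omega(g)g^{-1}$ and $U^\dagger=U^*\otimes\omega$. Suppose that $x\in K_1(W[G])$ satisfies $xx^\dagger=1$. Then there is an $x_0\in K_1(W[G])$ such that $x_0x_0^\dagger=1$, all the $\Det_\rho(x_0)$ are roots of unity, and
\[
\Det_U(x)\equiv\Det_U(x_0)\bmod4
\]
for every representation $U\cong U^\dagger$ that is free over $\cO/8$.
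\end{lem}

\begin{proof}
Call $z$ \emph{negligible} if $zz^\dagger=1$ and $\Det_U(z)\equiv1\bmod 4$ for all such $U$. It suffices to reach $\log x=0$ by dividing $x$ by negligible elements. Every $y/y^\dagger$ is negligible.

Here is a second source of negligible elements. Suppose that $g,g'$ are each conjugate to their inverses, that $\omega(g)=\omega(g')=-1$, and that $g^2$ is conjugate to $g'^2$. Let $P_g$ be the characteristic polynomial of $g$ on $U$. Self-duality shows that $g$ and $-g$ have the same characteristic polynomial, so $P_g(X)^2=P_{g^2}(X^2)=P_{g'}(X)^2$. Since $P_g+P_{g'}$ has leading coefficient $2$, Gauss's lemma gives $P_g\equiv P_{g'}\bmod4$. For $\rho\oplus\rho^\dagger$ in characteristic $0$ it gives equality. So, by (a), $f(g)/f(g')$ is negligible for every unit $f$ in the group ring of a cyclic group $\langle c\rangle$ whose order is the exponent of $G$. For $a\in W$, use (b) to choose $f$ with $\Log f=ac$. Then $\log f-ac$ is supported on the powers of $c^2$, so
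\begin{equation}\label{pair}
\log(f(g)/f(g'))=a([g]-[g']).
\end{equation}

Write $\log x=l_++l_-$, where $l_\pm$ is supported on the classes with $\omega=\pm1$. Let a bar denote $[g]\mapsto[g^{-1}]$. The hypothesis says that $\ov l_+=-l_+$ and $\ov l_-=l_-$. The image of $\Phi$ is supported on $\omega=1$, so (b) shows that both
\[
l_-\qquad\text{and}\qquad b=(1-\Phi/2)l_+-\Phi l_-/2
\]
are integral. Since $\Phi l_-=-(b+\ov b)$, the coefficients of $\Phi l_-$ at self-inverse classes are even. Hence $l_-$ is the sum of terms \eqref{pair} and of $z+\ov z$, where $z$ is integral and supported on $\omega=-1$. If $\Log y=z$, then the part of $\log(y/y^\dagger)$ supported on $\omega=-1$ is $z+\ov z$. We may therefore assume that $l_-=0$.

Now $\Log x=b=-\ov b$, so $b=z-\ov z$ with $z$ integral and supported on $\omega=1$. If $\Log y=z$, then $\log y$ is also supported on $\omega=1$. Thus $\Log(y/y^\dagger)=b$, and $x_0=xy^\dagger/y$ has logarithm $0$.
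\end{proof}

\section{Construction of local constants at $p$}\label{atp}

In this section we attach to every $(\varphi,\Gamma)$-module for $\bQ_p$ a basis of the determinant of its cohomology. We show that these bases are compatible with duality and integral.

\subsection{Iwasawa cohomology}\label{iw}
Let $\cR$ be the Robba ring over $E$ in the variable $X$, and let $t=\log(1+X)$. Let $D$ be a $(\varphi,\Gamma)$-module of rank $d$ over $\cR$, with Herr complex $C(D)$. There is a unique $(\varphi,\Gamma)$-stable $E$-line $\cL(D)$ that generates $\wedge^dD$. Let $\alpha$ and $\sgn(D)$ be the eigenvalues of $\varphi$ and of $-1\in\Gamma$ on it. If $D=D(V)$, then $\cL(D)$ and $\det V$ are canonically isomorphic over $W$.

Write $\Gamma=\bZ_p^\times=\Delta\times\gamma^{\bZ_p}$, where $\gamma=\exp(q)$, with $q=p$ for odd $p$ and $q=4$ for $p=2$. Put $T=\gamma-1$. Let $\cH\subset\cR_T$ be the ring of functions on the open unit disc and the Robba ring in $T$. Let $\iota$ be the involution $\gamma\mapsto\gamma^{-1}$. We use the following results of \cite[\S\S3.1, 4.2--4.4, 5.2]{KPX14}.
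\begin{enumerate}
\item The complex $C_\Iw(D)=[D\xrightarrow{\psi-1}D]_\Delta$, in degrees $1$ and $2$, is perfect over $\cH$. It computes the cohomology of the cyclotomic deformation. So its fibre at $T=0$ is $C(D)$, and Tate duality pairs it $\iota$-semilinearly with $C_\Iw(D^\vee)$.
\item The projection $1-\varphi\psi$ induces $\cR_T\otimes_\cH C_\Iw(D)\simeq D^{\psi=0}_\Delta[-1]$.
\item Up to a constant, (2) identifies Tate duality with the perfect pairing $\{\,,\}$ on $D^{\psi=0}\times(D^\vee)^{\psi=0}$ given by
\[
\res_\Gamma(\lambda\{x,y\})=\res_X\bigl(\langle\lambda x,y\rangle\,dX/(1+X)\bigr)\qquad(\lambda\in\cR(\Gamma)).
\]
Here $\res_\Gamma$ is the residue against $d\gamma/\gamma$ on the identity coset.
\end{enumerate}
These statements also hold in affinoid families. (For (2), both sides are then projective modules, and the projections for $D$ and $D^\vee$ respect perfect pairings.) Fix an $\cH$-basis $\theta$ of $\det C_\Iw(D)\otimes\cL(D)$.

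A unit $f$ on an annulus $r\le|T|\le r'$ factors uniquely as $f^+f^-$. Here $f^+$ is a unit on $|T|\le r'$, and $f^-$ is a power of $T$ times a unit on $r\le|T|\le\infty$ with value $1$ at $\infty$. If $|f-1|\le\eta<1$ on a circle, then $|f^\pm-1|\le\eta$ there too.

\subsection{The approximations}\label{approx}
For large $n$, put $\gamma_n=\exp(p^n)\in\Gamma$ and $Y_n=\gamma_n-1=(1+T)^{p^n/q}-1$. For $x\in D$, put $x^{(n)}=(1+X)\varphi^n(x)$. The module $D^{\psi=0}$ is induced from the $\gamma_n^{\bZ_p}$-module $(1+X)\varphi^n(D)$. We have
\[
Y_nx^{(n)}=(\wt Y_nx)^{(n)},\qquad\text{where}\quad\wt Y_n=(1+X)^{u_n}\gamma_n-1,\quad u_n=\frac{\exp(p^n)-1}{p^n}.
\]
Fix a basis $e=(e_i)$ of $D$ and a closed annulus $r_1\le|X|\le r_2$ near the boundary. On the sections of $D$ over it, $\wt Y_n$ tends to multiplication by $X$ in operator norm. So for all functions $f$ on this annulus, or on any circle in it,
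\begin{equation}\label{est}
\|f(\wt Y_n)-f(X)\|\le\eta_n\|f\|,\qquad\text{with }\eta_n\to0.
\end{equation}
Thus the $e_i^{(n)}$ form a basis of $D^{\psi=0}_\Delta$ over $B_n=\{r_1\le|Y_n|\le r_2\}$; this is how that vector bundle is constructed in \cite[\S3.1]{KPX14}. Moreover, changing $e$ by a matrix $M(X)$ changes $e^{(n)}$ by $M(Y_n)+o(1)$.

Take $r_2=r_1^{1/p}$, so that $B_n$ and $B_{n+1}$ share a circle. Write $\wedge e=h(X)e_0$ with $e_0\in\cL(D)$, and define a unit $f_n$ on $B_n$ by
\[
\eps_n(e):=\alpha^nh(Y_n)\,(e_1^{(n)}\wedge\dots\wedge e_d^{(n)})^{-1}\otimes e_0=f_n\theta .
\]
Another basis changes $\eps_n(e)$ by a factor $1+o(1)$. Since $\eps_{n+1}(e)=\eps_n(\varphi e)$, we get $f_{n+1}/f_n=1+o(1)$ on the common circle. Therefore the $f_n^+$ converge on closed subdiscs to some $f\in\cH^\times$, and the $f_n^-$ converge in the Gauss norm to some $a(D)\in T^\bZ(1+T^{-1}\cO[[T^{-1}]])$.

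Let $\eps(D)\in\det C(D)\otimes\cL(D)$ be the fibre of $f\theta$ at $T=0$. Neither $\eps(D)$ nor $a(D)$ depends on the choices. Using adapted bases, we see that both are multiplicative in short exact sequences.

\begin{prop}\label{hol}
We have $a(D)=1$. If $D_\beta$ denotes $D$ with $\varphi$ multiplied by $\beta$, then $\eps(D_\beta)$ is analytic in $\beta\in\bG_m$.
\end{prop}

\begin{proof}
The modules $D_\beta^{\psi=0}$ do not depend on $\beta$, and their bases $e^{(n)}$ differ by scalars. So $a(D_\beta)/a(D)=(\theta/\theta_\beta)^-$, where $\theta_\beta$ is a basis for $D_\beta$. By \S\ref{iw} for families, the coefficients of this series are analytic functions on $\bG_m$. They are bounded by $1$, hence constant. Thus $a(D_\beta)=a(D)$, the section $\theta$ is a basis for the whole family, and the second claim follows.

Suppose that $d=1$. We may now assume that $\alpha\notin p^\bZ$. Let $\cR^+\subset\cR$ be the ring of power series. Then $\psi-1$ is bijective on $D/\cR^+e_0$ and surjective on $\cR^+e_0$, and $1-\varphi$ is bijective on $\cR^+e_0$. So $1-\varphi$ identifies $C_\Iw(D)[1]$ with $((\cR^+)^{\psi=0}e_0)_\Delta$, which is free over $\cH$ on $(1+X)e_0$. Hence $\eps_n(e_0)$ is an $\cH$-basis, and $a(D)=1$.

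Next let $D_0\subset D$ be a submodule with $D/D_0\cong D_1/tD_1$, where $D_1$ has rank $1$. The fibre product of $D$ and $D_1$ over this quotient is an extension of $D_1$ by $D_0$, and also an extension of $D$ by $tD_1$. So in the Grothendieck group
\begin{equation}\label{schanuel}
[D_0]-[D]=[tD_1]-[D_1],
\end{equation}
whence $a(D_0)=a(D)$. By Sen theory, after enlarging $E$, we can go from $D$ to $tD$ by such steps: twist so that the Sen operator has eigenvalue $0$, apply Hilbert's Theorem 90 to its kernel, and repeat. Therefore $a(tD)=a(D)$.

Let $m=\#\Delta$. The module $t^mD$ is $D(m)$ with $\varphi$ multiplied by $p^m$, so $a(D(m))=a(D)$. On the other hand, twisting by $\chi_p^m$ only replaces $\gamma$ by $c\gamma$, where $c=\exp(mq)$. Regard $a=a(D)$ as an element of $E((\gamma^{-1}))$ with leading term $\gamma^k$. We get $a(c\gamma)=c^ka(\gamma)$, so $a=\gamma^k=T^k(1+T^{-1})^k$. But $T^{-k}a$ is congruent to $1$ modulo the maximal ideal of $\cO$, because this holds for the $T^{-k}f_n^-$. Hence $k=0$.
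\end{proof}

\begin{prop}\label{dual}
We have $\eps(D\oplus D^\vee)\doteq\sgn(D)\,o_{C(D)}\otimes\Pf$.
\end{prop}

\begin{proof}
Choose $e$ with $h=1$ and let $e^\vee$ be the dual basis. Put $y_j=(1+X)^{-1}\varphi^n(e_j^\vee)$. The residue of $(1+X)^b\varphi^n(f)\,dX/(1+X)$ vanishes if $p^n\nmid b$, and for $b=0$ it is the residue of $f\,dX/(1+X)$. So $\{e_i^{(n)},y_j\}$ is a function of $Y_n$. By \eqref{est}, applied to the powers of $X$, it equals $\delta_{ij}+o(1)$ on $B_n$.

If $\sigma_{-1}$ denotes the action of $-1\in\Gamma$, then $y_j=\sigma_{-1}((\sigma_{-1}e_j^\vee)^{(n)})$. In the $\Delta$-coinvariants we can drop the outer $\sigma_{-1}$. The eigenvalues of $\varphi$ on $\cL(D)$ and $\cL(D^\vee)$ are mutually inverse. So, up to a constant depending only on $d$, the pairing of $\eps_n(e)$ with $\eps_n(e^\vee)$ is $\sgn(D)(1+o(1))$.

Now take the factors $(\cdot)^+$, evaluate at $T=0$, and let $n\to\infty$. The only extra term comes from applying $\iota$ to the factor $f_n^-$ of $D^\vee$. For large $n$ this contributes its value at $T=-1$, which tends to $1$ by Proposition \ref{hol}.
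\end{proof}

\begin{prop}\label{intp}
For any $G_{\bQ_p}\to\cG$, the bases $\eps_p(V):=\eps(D(V))$ of $\det\RG(\bQ_p,V)\otimes\det V$ are integral.
\end{prop}

\begin{proof}
Fix $N$ and lattices $V^\circ$ in finitely many representations $V$. Choose a finite quotient $G$ of $\cG$ through which they all factor modulo $p^N$. Put $A=(W/p^N)[G]$ and $\mathbb D=W\mathbin{\hat\otimes}D((\bZ/p^N)[G])$. This is a right $A((X))$-module.

\emph{Choice of a basis.} Let $I=P\rtimes C_m\subset G$ be the image of the absolute Galois group of $\bQ_p^\ab$, which is also that of $\ov\bF_p((X))$. By the Katz--Gabber theorem \cite{Kat86}, the corresponding extension spreads out to an $I$-cover of $\bG_m$ that is an \'etale $P$-cover of the line with coordinate $X^{-1/m}$. Lift it to a $(W/p^N)[X^{-1/m}]$-algebra $B$.

The module $(B\otimes\bZ_p[G])^I$ is projective over $A[X^{-1}]$ and gives $\mathbb D$ over $A((X))$. Its completion at $\infty$ has the basis $b=\sum_{j=0}^{m-1}X^{-j/m}\pi_j$, where the $\pi_j$ are the primitive idempotents of the inertia group of a point above $\infty$. Projective $A[X^{-1}]$-modules are extended from $A$, as one checks modulo the radical. So our module has a basis $\mathbf e\equiv b\bmod X^{-1}$.

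Let $v$ be a basis of $V^\circ$. Then $\mathbf e\otimes v$ is a basis of $D(V^\circ/p^N)$, after an unramified enlargement of $E$. We lift it to a basis $e$ of the overconvergent lattice, and let $e_0$ correspond to $\wedge v$. Since $I$ acts trivially on $\det V^\circ/p^N$, the function $h$ reduces modulo $p^N$ to an invertible Laurent polynomial. It has the form $X^{-k}(1+c_1X^{-1}+\cdots)$, so the $c_i$ are nilpotent. As $Y_n$ is a distinguished polynomial in $T$, it follows that
\[
h(Y_n)^+\equiv1\bmod p^N.
\]

\emph{Reduction modulo $p^N$.} Statements (1) and (2) of \S\ref{iw} also hold for integral and torsion \'etale modules, functorially and compatibly with the overconvergent theory \cite[Ch.~VI]{Col10}, \cite[\S2]{Nak17b}. Take $\theta$ to come from a trivialization over $\Omega[[T]]$. For our basis $e$ and large $n$, convexity of Gauss norms gives $\|\wt Y_n-X\|\le r^2$ on every circle $|X|=r\in[r_1,1)$. So $f_n$ extends to an integral overconvergent unit, and it may be computed modulo $p^N$.

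Likewise, $\mathbf e^{(n)}$ is an $A((T))$-basis of $\mathbb D^{\psi=0}_\Delta$ for large $n$. Comparing it with $\theta$ gives an $x_n\in K_1(A((T)))$, independent of $V$, such that
\[
f_n\equiv\alpha^nh(Y_n)\Det_{V^\circ/p^N}(x_n)\bmod p^N .
\]
By Gaussian elimination, $K_1(A((T)))$ is generated by units of the local rings $\pi A\pi((T))$, for primitive idempotents $\pi$. By induction on the powers of the radical, each such unit has the form $u_-T^ku_+$, with $u_+\in\pi A\pi[[T]]^\times$ and $u_-\in1+T^{-1}\operatorname{rad}(\pi A\pi)[T^{-1}]$. So there is an $x_n^+\in K_1(A)$ with $f_n^+(0)\equiv\alpha^n\Det_{V^\circ/p^N}(x_n^+)$.

Finally, $\alpha$ is the determinant on $V$ of a fixed element of $G_{\bQ_p}$. For large $n$ we have $f_n^+(0)\equiv f(0)\bmod p^N$ for all our finitely many $V$.
\end{proof}

\section{Comparison with root numbers}\label{root}

We now relate local constants to root numbers and Bloch--Kato conditions. Away from $p$ the comparison is exact. At $p$ it leaves a sign, which will be removed in Proposition \ref{sone}.

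\subsection{The Bloch--Kato bases}\label{bk}
Let $D$ be either a representation of $G_{\bQ_\ell}$ with $\ell\ne p$, or a de Rham $(\varphi,\Gamma)$-module. In the first case, put $U=D^{I_\ell}$ and $t_D=0$. In the second, put $U=D_\cris$ and $t_D=D_\dR/\mathrm{Fil}^0$. The complex $C_f(D)=[U\to U\oplus t_D]$ has cohomology $H^0(D)$ and $H^1_f(D)$, and there is a triangle
\[
C_f(D)\to C(D)\to C_f(D^\vee)^*[-2]
\]
(see \cite{BK90} and \cite[\S\S2--3]{Nak17a}). It varies analytically under unramified twists. Indeed, the first map does, and the required null-homotopy exists uniquely over any annulus of twists, because the $C_f$ lie in degrees $\le1$ and the groups $H^1_f$ are orthogonal at each point.

Cancel the two copies of $U$ in each $C_f$, and multiply by $\eps(\WD(D))$. This gives a basis $\eps_\dR(D)$ of $\det C(D)$ in the first case, and of $\det C(D)\otimes\det D_\dR$ in the second. We identify $\det D_\dR$ with $\cL(D)$ by embedding $\bQ_p(\mu_{p^\infty})$ in $\bC_p$ and setting $t=1$.

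For all but finitely many unramified twists of $D$, we have $H^0=H^2=0$ and an exact sequence $0\to t_D\to H^1(D)\to t_{D^\vee}^*\to0$. If $b(D)$ is the resulting basis, then
\begin{equation}\label{gamma}
\eps_\dR(D)=\frac{\eps(\WD(D))L(D^\vee)}{L(D)}\,b(D),\qquad\text{where}\quad L(D)=\det(1-\phi\,|\,U)^{-1}.
\end{equation}
The scalar is the $\gamma$-factor, which is multiplicative in short exact sequences, as is $b$. By analyticity, $\eps_\dR$ is always multiplicative.

If $D$ is symplectic, then $C_f(D)$ is a Lagrangian, with basis $o_f$. The same cancellation is then used twice, so
\begin{equation}\label{sympl}
\eps_\dR(D)=w_\ell(D)\,o_f\quad\text{at }\ell\ne p,\qquad\eps_\dR(D)\doteq w_p(D)\,o_f\otimes\Pf\quad\text{at }p.
\end{equation}

The next statement is a weak form of results of Yasuda and Kakde (see \cite{Kak14}). We include a proof that covers $p=2$.

\begin{prop}\label{intl}
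For $\ell\ne p$, the bases $\eps_\ell(V):=\eps_\dR(V)$ are integral.
\end{prop}

\begin{proof}
The complex $\RG(\bQ_\ell,\Omega)$ is the fibre of $1-\phi$ on the perfect complex $\RG(I_\ell,\Omega)$. Cancellation gives integral bases $k(V)$. Since $H^1(I_\ell,V)$ is dual to $(V^\vee)^{I_\ell}$, formula \eqref{gamma} and the functional equation give, first for generic twists and then always,
\[
\eps_\ell(V)=\det V(-1)\,\eps_0(V^\vee)^{-1}k(V),\qquad\text{where}\quad\eps_0(V)=\eps(\WD(V))\det(-\phi\,|\,V^{I_\ell}).
\]
So it suffices to show that $\eps_0$ is determinantal.

The image $P$ of wild inertia in $\cG$ is a finite $\ell$-group. Each irreducible representation $\tau$ of $P$ extends to a representation $\wt\tau$ over $W$, with finite image, of its stabilizer $G_F$. Indeed, the obstruction has $\ell$-power order, and the tame quotient has $\ell$-cohomological dimension $1$. Then
\[
V=\textstyle\bigoplus_\tau\Ind_F^{\bQ_\ell}(\wt\tau\otimes U_\tau),\qquad U_\tau=\Hom_P(\wt\tau,V),
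\]
where $\tau$ runs over conjugacy classes. Each $U_\tau$ is tame and is obtained from $V$ by tensoring with a projective $W[[\cG]]$-module.

For $\tau\ne1$, Deligne and Henniart \cite[Thm.~4.6]{DH81} show that the summand contributes $c^{\dim U_\tau}\det U_\tau(y)$, with $c\in W^\times$ and $y\in F^\times$ depending only on $\wt\tau$. This is determinantal.

The tame representation $U_1$ defines a lisse sheaf on $\bG_m$ over $\bF_\ell$. Up to a factor of the shape just treated, $\eps_0(U_1)$ is the determinant of $-\phi$ on $H^1_c$ of its tensor product with an Artin--Schreier sheaf. This is the cohomological formula for Gauss sums \cite[\S3.5]{Lau87}. It is determinantal because $\RG_c$ of a sheaf of projective modules is perfect.
\end{proof}

\begin{prop}\label{sign}
There is a function $s$ on symplectic de Rham $(\varphi,\Gamma)$-modules such that
\[
\eps(D)\doteq s(D)\,w_p(D)\,w_\infty(D)\,o_f\otimes\Pf .
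\]
It is multiplicative, and $s(D)=1$ if the class of $\WD(D)$ in the Grothendieck group of the Weil group is even. In particular, $s(D)=\pm1$.
\end{prop}

\begin{proof}
Let $D=D'\oplus D'^\vee$, where $D'$ is de Rham with weights $k_i$, of which $n$ are $\le0$. Then
\[
w_p(D)=\sgn(D')(-1)^{\sum k_i},\qquad w_\infty(D)=(-1)^{n+\sum k_i},\qquad o_f=(-1)^no_{C(D')},
\]
the last by \eqref{split}. By Proposition \ref{dual}, we can choose the constants in the defining formula so that $s=1$ on all hyperbolic modules.

The ratio $r=\eps/\eps_\dR$ is a homomorphism on the Grothendieck group of de Rham modules. By \eqref{sympl}, $s\doteq r\,w_\infty$. Testing on hyperbolic modules shows that the implied constants are multiplicative in $g$, so $s$ is multiplicative.

By Berger \cite{Ber08}, de Rham modules correspond to filtered $(\varphi,N,G_{\bQ_p})$-modules, with no admissibility condition. Changing one jump of the filtration by $1$ is a step \eqref{schanuel} with $D_1=t^k\cR$. So a de Rham module with weights $k_i$ has class
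\[
[D_0]+\textstyle\sum_i([t^{k_i}\cR]-[\cR]),
\]
where $D_0$ has the same Weil--Deligne representation and all weights $0$. The class $[D_0]$ depends only on the semisimplified Weil representation. If the class of $\WD(D)$ is even, it follows that $D$ has the same class and the same weights as a hyperbolic module. Hence $s(D)=1$. The last claim follows by considering $D\oplus D$.
\end{proof}

\section{Invariance under congruences}\label{glob}

We now combine the local constants to prove Theorem \ref{A}. For a geometric symplectic representation $V$ of $G_\bQ$, we write $s(V)$ for the sign of its $(\varphi,\Gamma)$-module at $p$.

Let $S\ni p$ be a finite set of primes. Let $G_S$ be the Galois group of the maximal extension of $\bQ$ unramified outside $S\cup\{\infty\}$, and let $c\in G_S$ be a complex conjugation. Let $\cG$ be a $p$-adic Lie quotient of $G_S$ through which $\chi_p$ factors.

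\begin{prop}\label{u}
There are a determinantal function $u$ on $\cG$ and a constant $\kappa$ such that
\[
u(\rho)u(\rho^\vee)=\kappa^{\dim\rho}\quad\text{for all }\rho,\qquad u(V)=\kappa^{g}\,\delta(V)s(V)
\]
for all geometric symplectic $V$ of dimension $2g$.
\end{prop}

\begin{proof}
Put $C=\bigoplus_{\ell\in S}\RG(\bQ_\ell,-)$ and
\[
\RG_+=\fib(\RG(G_S,-)\to\RG(\bR,-)),\qquad\RG_c=\fib(\RG_+\to C).
\]
With coefficients in $\Omega$, these are perfect, also for $p=2$ \cite[\S1.6]{FK06}. Their classes are $-[\Omega]$, $-[\Omega]$ and $0$. Let $Z$ be the cone of the cup product map $\RG_c(\Omega)\to\RG_+(\Omega^\vee)^*[-3]$.

\emph{The real place.} The Tate cohomology of $\langle c\rangle$ with coefficients in $\Omega$ vanishes. So Poitou--Tate duality shows that the only cohomology of $Z$ is $H^0=\Omega^{c=1}$ and $H^2=\Omega/(1+c)\Omega$. We claim that, compatibly with these identifications,
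\begin{equation}\label{real}
Z\simeq[\Omega\xrightarrow{1-c}\Omega\xrightarrow{1+c}\Omega].
\end{equation}
This is clear for odd $p$. For $p=2$, the complex $Z$ is classified by an element of
\[
\operatorname{Ext}^3_\Omega(H^2,H^0)=H^3\bigl(\langle c\rangle,\bZ_2[[\langle c\rangle\backslash\cG]]\otimes\mathrm{sign}\bigr)=\bF_2[[\langle c\rangle\backslash Z_\cG(c)]],
\]
and these elements are compatible as $\cG$ grows.

The centralizer of $c$ in $G_S$ is $\langle c\rangle$. To see this, let $y$ centralize $c$, and let $H\ni c$ be an open subgroup. The real places of its fixed field defined by $1$ and by $y$ induce the same map on $H^3(H,\bF_2)$. By Tate's theorem, this group surjects onto the sum of the local groups at the real places. So the two places coincide, and $y\in H$.

By compactness, the class of $Z$ therefore lies in $\bF_2\cdot1$. It is nonzero, since $Z$ is perfect and $\Omega^{c=1}$ is not. The right side of \eqref{real} has this same class, which proves the claim.

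\emph{Definition of $u$.} We obtain isomorphisms, defined over $\Omega$,
\[
\det C(V)\cong\det\RG_+(V)\otimes\det\RG_+(V^\vee)^{-1}\otimes\det Z(V),\qquad\det Z(V)\cong\det V .
\]
Choose integral bases $z(V)$ of $\det\RG_+(V)\otimes\det V$ coming from a trivialization over $\Omega$. Then $z(V)\otimes z(V^\vee)^{-1}$ gives integral bases $\theta(V)$ of $\det C(V)\otimes\det V$. By Propositions \ref{intp} and \ref{intl}, the function
\[
u(V)=\theta(V)\big/\textstyle\bigotimes_{\ell\in S}\eps_\ell(V)
\]
is determinantal.

Let $V$ be symplectic, and let $o_S$ be the basis given by the Lagrangian $\RG(G_S,V)\to C(V)$. The bases $z(V)$ and $z(V^\vee)$ correspond under $V\cong V^\vee$, so they cancel. By \eqref{real}, the remaining difference between $\theta(V)$ and $o_S\otimes\Pf$ depends only on the symplectic space $V$ with its involution $c$. All such spaces of a given dimension are isomorphic. Hence $\theta(V)\doteq o_S\otimes\Pf$.

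\emph{Evaluation.} Let $V=\rho\oplus\rho^\vee$. By \eqref{split} and the global Euler characteristic formula, $o_S\doteq\det\rho(c)\,o_{C(\rho)}$. By Proposition \ref{dual}, \eqref{sympl} and \eqref{split},
\[
\textstyle\bigotimes_\ell\eps_\ell(V)\doteq\prod_{\ell\in S}\det\rho|_{G_{\bQ_\ell}}(-1)\cdot o_{C(\rho)}\otimes\Pf .
\]
The product equals $\det\rho(c)$ by reciprocity, so $u(V)\doteq1$. Since $u$ is multiplicative, $u(V)=\kappa^{\dim\rho}$ for some $\kappa$.

Now let $V$ be geometric. The fibre of $\RG(G_S,V)\oplus\bigoplus_\ell C_f\to C(V)$ has $H^0=H^0(\bQ,V)$ and $H^1=H^1_f(\bQ,V)$. Lemma \ref{ratio}, \eqref{sympl} and Proposition \ref{sign} give $u(V)\doteq\delta(V)s(V)$. To find the constant, take $V=(E\oplus E(1))^g$. Here $h^0=g$, $H^1_f=0$ and $w(V)=(-1)^g$, so $\delta(V)=s(V)=1$, while $u(V)=\kappa^g$.
\end{proof}

\subsection{Hyperelementary groups}\label{sol}
Call a finite group \emph{hyperelementary} if it has the form $C\rtimes P$, with $C$ cyclic of odd order and $P$ a $2$-group. By Solomon's induction theorem, an odd multiple of the trivial character of any finite group is a $\bZ$-combination of characters $\Ind_H\mathbf 1$ with $H$ hyperelementary.

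A character $\psi$ of $C$ extends to its stabilizer $C\rtimes P_\psi$, trivially on $P_\psi$. The irreducible representations of $C\rtimes P$ in characteristic $2$ are the $\Ind\ov\psi$, one for each orbit of $\psi$. Such a representation is self-dual exactly when the orbit contains $\psi^{-1}$.

\begin{prop}\label{even}
If $V$ is a geometric symplectic representation of $G_\bQ$ and $\ov V$ is even, then $\delta(V)s(V)=1$.
\end{prop}

\begin{proof}
Write $\ov V=y+y^\vee$. If $p$ is odd, lift $y$ to a virtual Artin representation and choose $\cG$ large enough. Proposition \ref{u} then shows that $u(V)\equiv\kappa^g$ modulo the maximal ideal, which suffices. From now on, let $p=2$.

\emph{Step 1: reduction to a hyperelementary image.} Let $\omega$ be the quadratic character of $\bQ(i)$. Since $\sqrt5\in1+2W$, there is a character $\nu$ that factors through $\chi_2$, has values in $1+2W$, and satisfies $\nu^2=\chi_2\omega$ and $\nu(c)=1$. Then $(\rho\nu)^\vee=\rho^\dagger\nu$, in the notation of Lemma \ref{K1}.

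After a ramified extension of $E$, there is a self-dual lattice $V^\circ\subset V$. Put $U=(V^\circ\otimes\nu^{-1})/8$, which is symplectic with multiplier $\omega$. The function $\delta s$ is multiplicative with values $\pm1$. By \S\ref{sol}, it suffices to treat $\Ind_F^\bQ(V|_{G_F})$, where $G_F$ acts on $U$ and $\omega$ through a hyperelementary group $C\rtimes P$.

Decompose $U=\bigoplus U_\psi$ under $C$, and write $U_\psi=\psi\otimes U'_\psi$ with $U'_\psi$ a representation of $P_\psi$. If $L_\psi$ is the fixed field of $C\rtimes P_\psi$, then
\begin{equation}\label{blocks}
\Ind_F^\bQ U=\textstyle\bigoplus_{\text{orbits of }\psi}\Ind_{L_\psi}^\bQ(\psi\otimes U'_\psi).
\end{equation}
Consider a self-inverse orbit, and write $L=L_\psi$. The rank $r$ of $U_\psi$ is even, because $\ov V$ is even. If $\psi\ne1$, let $L_0$ be the fixed field of the stabilizer of $\{\psi,\psi^{-1}\}$, and let $\tau$ generate the Galois group of the quadratic extension $L/L_0$.

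Every $\tau$-invariant element of $G_L^\ab$ is a transfer from $G_{L_0}^\ab$. This follows from Hilbert's Theorem 90 for idele classes and the vanishing of $H^1$ of their connected component \cite[\S8.2]{NSW08}. By compactness, there is a finite $2$-group quotient $Q_\psi\twoheadrightarrow P_\psi$ of $G_L$, cutting out a Galois extension of $L_0$, with the following property: every $\tau$-invariant element of $Q_\psi^\ab$ has the same image in $P_\psi^\ab$ as some transfer. For $\psi=1$, put $Q_\psi=P$ and $\tau=1$.

Choose a finite quotient $G$ of $G_\bQ$ through which $\omega$, $\Ind_F^\bQ U$ and all the $\Ind_L^\bQ(\psi\otimes W[Q_\psi])$ factor. Choose $S$ and $\cG$ so that $G$ and $\Ind_F^\bQ V$ factor through $\cG$.

\emph{Step 2: an element of norm $1$.} The values $u(\nu)$ and $u(\omega\nu)$ lie in $W^\times$, are congruent modulo $2$, and have product $\kappa$. So $u(\nu)\frac{1+c}2+u(\omega\nu)\frac{1-c}2$ is a unit of $W[\langle c\rangle]$. Dividing $u$ by its determinant, we may assume that $\kappa=1$.

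Approximate $u$ modulo $2^N$ on $\Ind_F^\bQ V$ and on the $\rho\nu$, for $\rho$ irreducible on $G$. Pushing forward along $g\mapsto\nu(g)g$ gives an $x\in K_1(W[G])$. The errors $u(\rho\nu)/\Det_\rho(x)$ are Galois equivariant over $W[1/2]$, since $u$ is a limit of equivariant functions. For large $N$, they are therefore the determinants of a central element of $1+8W[G]$. After correcting $x$ by this element, we have
\[
\Det_\rho(x)=u(\rho\nu)\quad\text{for all }\rho,\qquad\Det_{\Ind U}(x)\equiv u(\Ind V)\bmod8 .
\]
Then $xx^\dagger=1$ by \S\ref{oliver}(a). Let $x_0$ be as in Lemma \ref{K1}. Since $u(\Ind V)=\pm1$ is detected modulo $4$, it remains to show that $\Det_{\Ind U}(x_0)=1$.

\emph{Step 3: the summands.} The orbits in \eqref{blocks} that are not self-inverse come in pairs $X\oplus X^\dagger$. Such a pair contributes $\Det_X(x_0x_0^\dagger)=1$.

For a self-inverse orbit, the bimodule $\Ind_L^\bQ(\psi\otimes W[Q_\psi])$ maps $x_0$ to an element of $K_1(W[Q_\psi])$ whose determinants are roots of unity. By \S\ref{oliver}(c), this element is some $\zeta h$. So the orbit contributes
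\[
\zeta^r\det U'_\psi(h).
\]
For every character $\mu$ of $Q_\psi$, we have $\Ind(\psi\mu)^\dagger=\Ind(\psi\,(\mu^\tau)^{-1}\omega)$. Thus $x_0x_0^\dagger=1$ gives $\zeta^2\mu(h/h^\tau)\omega(h)=1$ for all $\mu$. This means that
\[
h^\tau=h\qquad\text{and}\qquad\zeta^2\omega(h)=1 .
\]
If $\psi=1$, then $U_\psi$ is symplectic, so $\det U'_\psi=\omega^{r/2}$. The contribution is $(\zeta^2\omega(h))^{r/2}=1$.

If $\psi\ne1$, then $h$ agrees in $P_\psi^\ab$ with $\Ver(y)$ for some $y\in G_{L_0}$. Hence $\omega(h)=\omega(y)^2=1$, and $\zeta^r=1$. Also $\psi(\Ver y)=1$, because $\psi^\tau=\psi^{-1}$ has odd order. The module $\Ind_L^{L_0}U_\psi=U_\psi\oplus U_{\psi^{-1}}$ is symplectic of rank $2r$, and $r$ is even. The formula for the determinant of an induced representation now gives
\[
\det U'_\psi(h)=\det U_\psi(\Ver y)=\det(\Ind_L^{L_0}U_\psi)(y)=\omega(y)^r=1 .\qedhere
\]
\end{proof}

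\begin{prop}\label{sone}
We have $s(D)=1$ for every symplectic de Rham $(\varphi,\Gamma)$-module $D$.
\end{prop}

\begin{proof}
Modulo even classes, the Weil representation of $D$, twisted by $|\cdot|^{-1/2}$, is a sum of irreducible symplectic representations. These have finite image. By the induction theorem for symplectic characters \cite{Mar77}, their sum is congruent modulo even classes to a sum of representations $\Ind_F^{\bQ_p}\sigma$, where $F/\bQ_p$ is finite and $\sigma$ is irreducible of dimension $2$ with trivial determinant. By Proposition \ref{sign}, it suffices to find, for each such $\sigma$, one module with Weil representation $\Ind\sigma\otimes|\cdot|^{1/2}$ and with $s=1$.

We use Nekov\'a\v{r}'s theorem \cite[Thm.~1.4]{Nek13}: for every $p$, the conjecture \eqref{par} holds for a Hilbert newform of parallel weight $2$ and trivial character that is a twist of Steinberg at some finite place. (Such a form has no complex multiplication.) We also use local--global compatibility for these forms, including above $p$ \cite{Sai09}.

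Choose a totally real field $F_0$ with $F_0\otimes\bQ_p=F$. Choose a totally definite quaternion algebra $B/F_0$ that is split at $p$ and ramified at a finite place $v$. Consider automorphic forms on $B^\times/F_0^\times$ whose level is $\cO_{B,v}^\times$ at $v$, and is so small at an auxiliary place that all stabilizers are trivial. For any compact open subgroup of $\PGL_2(F)$, the space of forms is then an exact and faithful functor of the coefficient module.

The supercuspidal representation $\pi_\sigma$ of $\PGL_2(F)$ attached to $\sigma$ is compactly induced from a compact open subgroup \cite{BH06}. Using the inducing representation as coefficients, we find an eigenform $f$ with component $\pi_\sigma$ at $p$. By exactness, its eigenvalues modulo $p$ occur with coefficients in an irreducible mod $p$ representation of $\PGL_2(\cO_F)$. That representation is a constituent of the reduction of a principal series of $\PGL_2$ over the residue field. By exactness and the Deligne--Serre lifting lemma, $f$ is congruent to an eigenform $f'$ whose component at $p$ is not supercuspidal.

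Let $V$ and $V'$ be the inductions to $G_\bQ$ of the symplectic representations attached to $f$ and $f'$. Both satisfy $\delta=1$. This is Nekov\'a\v{r}'s theorem, unless $f'$ generates a one-dimensional automorphic representation. In that case $V'$ is hyperbolic, and Propositions \ref{sign} and \ref{even} apply. The Weil class of $V'$ at $p$ is even, so $s(V')=1$. Finally, $\ov V=\ov V'$, so Proposition \ref{even} applied to $V\oplus V'$ gives $s(V)=1$.
\end{proof}

\begin{thm}\label{cong}
Let $V$ be a geometric symplectic $p$-adic representation of $G_K$. If $\ov V$ is even, then $\delta(V)=1$. If $V'$ is another such representation with $\ov V'=\ov V$, not necessarily even, then $\delta(V)=\delta(V')$.
\end{thm}

\begin{proof}
Induce to $\bQ$ and combine Propositions \ref{even} and \ref{sone}. For the second claim, apply the first to $V\oplus V'$.
\end{proof}

\section{Reduction of the parity conjecture to Jacobians}\label{jac}

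Throughout this section, $p=2$ and we assume the hypothesis of Theorem \ref{C}. Let $N(K)\subset R(K)$ be the subgroup generated by the even classes and by the $\ov V$ with $\delta(V)=1$. These subgroups are preserved by induction. By Theorem \ref{cong}, every geometric symplectic $V$ with $\ov V\in N(K)$ has $\delta(V)=1$.

To produce elements of $N(K)$, we construct Jacobians that see a given dihedral representation modulo $2$ and are even modulo an odd prime.

\begin{prop}\label{dih}
Let $L/K$ be a quadratic extension with involution $\tau$, and let $\psi$ be a character of $G_L$ of odd order with $\psi^\tau=\psi^{-1}$. Then $\Ind_L^K\ov\psi\in N(K)$.
\end{prop}

\begin{proof}
We induct on the number of primes that divide the order of $\psi$. If $\psi=1$, the class is even. Otherwise write $\psi=\psi'\psi_\ell$, where $\psi_\ell$ has order $\ell^k>1$ and $\psi'$ has order prime to $\ell$.

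\emph{A family joining $\psi$ to $\psi'$.} Let $\mu$ be $\bZ/\ell^k$ twisted by the character of $L/K$, so that $\psi_\ell\in H^1(K,\mu)$. The Cartier dual of $\mu$ is split by a cyclic extension, because $(\bZ/\ell^k)^\times$ is cyclic. By \cite[\S\S0--1]{CTS87}, there is an exact sequence
\[
1\to\mu\to T'\to\operatorname{Res}_{B/K}\bG_m\to1
\]
with $B$ an \'etale $K$-algebra and $T'$ a flasque torus split by the same extension. By the Endo--Miyata theorem, $H^1(K,T')=0$. So $\psi_\ell$ is the image of an element of $B^\times$. We may change this element by $\ell^k$-th powers. As $\ell$ is odd, we may thus take it to be a square $\beta^2$ that generates $B$ and has $\beta^2-1\in B^\times$.

Let $\Sigma\subset\bP^1_K$ be the union of the point $x=1$ and of $\operatorname{Spec}B$, embedded by $x=\beta^2$. Pull back the $\mu$-torsor $T'$ along
\[
x\mapsto(x-\beta^2)/(x-1).
\]
This gives a character $\Psi_\ell$ of $\pi_1((\bP^1\setminus\Sigma)_L)$ that is inverted by $\tau$. It specializes to $\psi_\ell$ at $0$ and to $1$ at $\infty$. Put
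\[
\cF=\Ind_L^K(\psi'\Psi_\ell),\qquad\cF'=\Ind_L^K\psi'.
\]
These are orthogonal local systems with dihedral monodromy. Let $\xi$ be the quadratic local system defined by $\sqrt x$. It is ramified at $0$ and $\infty$, and its stalks at the points of $\Sigma$ are trivial Galois modules, because $x$ is a square there.

\emph{The cohomology of the family.} Let $j\colon U=\bG_m\setminus\Sigma\hookrightarrow\bP^1$. For an orthogonal local system $\mathcal A$ on $U$ with finite monodromy, put
\[
M(\mathcal A)=H^1(\bP^1_{\ov K},j_*\mathcal A)(1).
\]
For every place $\lambda$ of $\ov\bQ$, this gives a geometric symplectic $\lambda$-adic representation. It is an isotypic multiplicity space in the Tate module of the Jacobian of the cover that trivializes $\mathcal A$. (If the cover is not geometrically connected, this Jacobian is a product of Weil restrictions of Jacobians.)

Let $\mathsf e(\mathcal A)$ be the class of $\RG_c(U_{\ov K},\mathcal A)(1)$. Its reduction depends only on the semisimplified reduction of $\mathcal A$. The groups $H^0(j_*\mathcal A)(1)$ and $H^2(j_*\mathcal A)(1)$ are dual under ${}^\vee$. So, modulo even classes, $-[M(\mathcal A)]$ is the sum of $\mathsf e(\mathcal A)$ and the twisted stalks of $j_*\mathcal A$ outside $U$. The stalks of $j_*\cF$ and $j_*(\cF\xi)$ agree along $\Sigma$, and the latter vanishes at $0$ and $\infty$. For $V=M(\cF\xi)\oplus M(\cF)$ we obtain, modulo even classes,
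\begin{equation}\label{euler}
[V]\equiv\mathsf e(\cF)-\mathsf e(\cF\xi)+[\cF_0(1)]+[\cF_\infty(1)].
\end{equation}

If $\lambda\mid2$, then $\xi$ has trivial reduction. So \eqref{euler} gives
\begin{equation}\label{two}
\ov V_\lambda\equiv\Ind_L^K\ov\psi+\Ind_L^K\ov\psi'
\end{equation}
modulo even classes. If $\lambda\mid\ell$, then $\cF$ and $\cF'$ have the same semisimplified reduction, so we may replace $\cF$ by $\cF'$ in the reduction of the right side of \eqref{euler}. The same formula holds for $\cF'$, and $M(\cF')=M(\cF'\xi)=0$. So $\ov V_\lambda$ is even, and Theorem \ref{cong}, applied at the prime $\ell$, gives $\delta(V_\lambda)=1$.

\emph{Changing the prime.} The Weil--Deligne representations of an abelian variety with a finite group action form compatible systems, including at the residue characteristic \cite{SGA7,CI99}. So $w(V_\lambda)$ is independent of $\lambda$. By the finiteness of the Tate--Shafarevich group, $\dim H^1_f(K,V_\lambda)$ is a multiplicity in a Mordell--Weil group, so it too is independent of $\lambda$. Also $H^0(K,V_\lambda)=0$.

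Therefore $\delta(V_\lambda)=1$ for $\lambda\mid2$ as well. By \eqref{two} and the induction hypothesis, $\Ind_L^K\ov\psi\in N(K)$.
\end{proof}

\begin{thm}\label{main}
If the Tate--Shafarevich groups of Jacobians over number fields are finite, then \eqref{par} holds for every geometric symplectic $2$-adic representation $V$ of every number field $K$.
\end{thm}

\begin{proof}
It suffices to show that $\ov V\in N(K)$. By \S\ref{sol}, an odd multiple of $\ov V$ is a combination of classes induced from fields over which the residual image is hyperelementary. Since $2\ov V$ is even, we may assume that the residual image is hyperelementary over $K$.

Each nontrivial self-dual constituent of $\ov V$ is then induced from a representation of the type treated in Proposition \ref{dih}. It therefore lies in $N(K)$ and has even dimension. The constituents that are not self-dual pair up into even classes. As $\dim V$ is even, the trivial representation has even multiplicity. Hence $\ov V\in N(K)$.
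\end{proof}

\end{document}
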